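\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb,enumerate}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\Bin}{\operatorname{Bin}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\sm}{\setminus}
\newcommand{\sub}{\subseteq}

\title{The final graph of the triangle-free process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be the maximal triangle-free graph on $n$ vertices produced by the triangle-free process. We determine its number of edges, and all of its degrees, up to a factor $1\pm n^{-c}$. This sharpens the asymptotic formula of Bohman and Keevash and of Fiz Pontiveros, Griffiths and Morris. We also prove the conjecture of Bohman and Keevash that $G$ has independence number $(1+o(1))\sqrt{2n\log n}$, and show that its chromatic number is $(1+o(1))\sqrt{n/(2\log n)}$. The last two results come from a coupling: on any fixed set of at most $n^{1-\delta}$ vertices, $G$ is contained in a binomial random graph of asymptotically the same density.
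\end{abstract}

\section{Introduction}

The triangle-free process builds a maximal triangle-free graph by random greedy choices. It starts from the empty graph $G(0)$ on $[n]$. Given $G(i)$, with edge set $E(i)$, call a non-edge \emph{open} if its ends have no common neighbour, and write $O(i)$ for the set of open pairs. The next graph $G(i+1)$ is formed by adding a uniformly random member of $O(i)$. We write $G$ for the graph reached when no open pair is left.

Bollob\'as and Erd\H{o}s proposed the process as a source of Ramsey graphs, and Erd\H{o}s, Suen and Winkler \cite{ESW} gave the first analysis. Bohman \cite{B} found the order of magnitude of the size and independence number of $G$, thereby reproving Kim's bound \cite{Kim} $R(3,t)=\Omega(t^2/\log t)$. Bohman and Keevash \cite{BK} and, independently, Fiz Pontiveros, Griffiths and Morris \cite{FGM} then showed that with high probability
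\begin{equation}\label{eq:old}
e(G)=\Big(\tfrac1{2\sqrt2}+o(1)\Big)n^{3/2}\sqrt{\log n}
\qquad\text{and}\qquad
\alpha(G)\le(1+o(1))\sqrt{2n\log n},
\end{equation}
whence $R(3,t)\ge(1/4-o(1))t^2/\log t$. Other constructions have since raised the constant to $1/3$ (Campos, Jenssen, Michelen and Sahasrabudhe \cite{CJMS}) and to $1/2$ (Hefty, Horn, King and Pfender \cite{HHKP}). For the process itself, \eqref{eq:old} has to our knowledge remained the best result. In particular, the known lower bound on $\alpha(G)$, given by a neighbourhood, is only half of the upper bound. Bohman and Keevash \cite[Section 8]{BK} conjectured that the upper bound is the truth.

The tracking in \cite{BK,FGM} stops while a small constant fraction of the edges is still to come. In this paper we follow the process to termination. Define $\Psi=\Psi(n)$ by
\[ \int_0^\Psi \exp(u^2)\,du=\sqrt n. \]
The integral is asymptotic to $\exp(\Psi^2)/2\Psi$, so $\Psi^2=\frac12\log(2n\log n)+o(1)$. Our first result strengthens \cite[Theorem 1.1]{BK} to a formula with a power-saving error.

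\begin{theo}\label{edges}
There is an absolute constant $c>0$ such that with high probability every vertex of $G$ has degree $(1\pm n^{-c})\Psi\sqrt n$. In particular, with high probability
\[ e(G)=(1\pm n^{-c})\tfrac12\Psi n^{3/2}
=\tfrac1{2\sqrt2}\,n^{3/2}\sqrt{\log n+\log\log n+\log 2+o(1)}. \]
\end{theo}

\noindent We also prove the conjecture on independent sets, in a stronger form.

\begin{theo}\label{indep}
With high probability,
\[ \alpha(G)=(1+o(1))\sqrt{2n\log n}\qquad\text{and}\qquad
\chi(G)=(1+o(1))\sqrt{\frac{n}{2\log n}}. \]
\end{theo}

\noindent The upper bound on $\chi(G)$ is half of what follows from Molloy's theorem \cite{Mo} on triangle-free graphs. We obtain no new bound on $R(3,t)$: Theorem \ref{indep} shows that the typical outcome of the process gives exactly the constant $1/4$.

Theorem \ref{indep} rests on a comparison with the binomial random graph $G_{A,p}$ on a vertex set $A$.

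\begin{theo}\label{couple}
For every $\delta>0$ there is $c>0$ with the following property. For any fixed $A\sub[n]$ with $|A|\le n^{1-\delta}$, and $p=(1+n^{-c})\Psi/\sqrt n$, there is a coupling in which $G[A]\sub G_{A,p}$ with high probability.
\end{theo}

\noindent Some restriction on $|A|$ is needed, since at this density a triangle-free subgraph of $G_{[n],p}$ contains at most about half of its edges \cite{CG,Sch}.

The number $\Psi$ has a simple explanation. Offer the pairs at independent uniform times in $[0,1]$. If the graph at time $s$ has density $\varphi(s)/\sqrt n$, an offered pair should be accepted with probability about $\exp(-\varphi^2)$. Then $\varphi'=\sqrt n\exp(-\varphi^2)$, so $\varphi(1)=\Psi$. This equation appears in the work of Spencer \cite{Sp0}, Kim \cite{Kim} and Wolfovitz \cite{W}.

The next section describes the strategy, records what we use from \cite{BK} and states our main technical result, Theorem \ref{final}. Section \ref{sec:couple} deduces Theorem \ref{couple} from it. Theorem \ref{final} is proved over Sections \ref{sec:local}, \ref{sec:stable} and \ref{sec:search}. Theorems \ref{edges} and \ref{indep} follow in Section \ref{sec:apps}, and Section \ref{sec:conclude} lists some open questions.

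\section{Overview of the proof}

\subsection{Strategy}

We cut the process at the step $m$ where the analysis of \cite{BK} ends. After step $m$, the fate of an open pair can be decided by a recursive search through the pairs that might close it. We compare this with a search on a tree with independent birth times, and show that the equations for survival in the tree are stable.

This plan is the one used for the triangle removal process by Keevash \cite{Ke} and by OpenAI \cite{OAI}. It goes back to Spencer \cite{Sp}, and the order of search is that of Nguyen and Onak \cite{NO}. Our setting differs in two ways. First, a pair can be closed by the joint action of two others, so the process is not a greedy matching and needs its own search and stability estimates. Second, we need the joint law of many pairs at once. The input to our stability estimate is the mixing of walks along fans and ladders, an idea from \cite{FGM,BK}.

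The outcome is that the edges added inside $A$ after step $m$ lie in a binomial random subset of the pairs open at step $m$. We then show that a statement of this form passes from step $i+1$ back to step $i$, with a smaller density. At step $0$ all pairs are open, and the statement is Theorem \ref{couple}.

\subsection{Variables and known estimates}

Fix a sufficiently small $\eps\le10^{-6}$ with $1/\eps$ an integer. Implied constants may depend on $\eps$, the notation $\Ot$ hides powers of $\log n$, and `whp' means with probability $1-o(1)$. Put
\[ L=\sqrt{\log n},\quad M=3/\eps,\quad \gamma=n^{-0.49\eps},\quad \beta=n^{-\eps/5},\quad
m=\Big\lfloor\tfrac12\sqrt{1/2-\eps}\,Ln^{3/2}\Big\rfloor. \]
At step $i$ the densities of edges and open pairs are about $\psi_i/\sqrt n$ and $a_i/\sqrt n$, where
\[ \psi_i=2in^{-3/2},\qquad a_i=\exp(-\psi_i^2)\sqrt n. \]
For $i\le m$ we have $a_i\ge n^\eps$ and $\eps L/2\le\Psi-\psi_i\le 0.8L$. We also write
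\[ a=a_m=(1+o(1))n^\eps,\qquad D=2\psi_m a,\qquad \pi=(\Psi-\psi_m)/a. \]
As in \cite{BK}, $Y_u$ is the degree of $u$ and $X_u$ is the number of open pairs at $u$. Also, $Y_{uv}$ counts the $w$ with $uw$ open and $vw$ an edge, and $X_{uv}$ counts the $w$ with $uw$ and $vw$ both open.

A \emph{pattern} is a graph on a set $V$ of at most $M^3$ vertices, with a \emph{base} $V_0\sub V$, whose pairs are each marked `edge' or `open', and in which no triangle has two pairs marked `edge'. For $V_0\subsetneq S\sub V$, let $e_S$ and $o_S$ count the pairs of each kind that lie in $S$ but not in $V_0$, and let
\[ \sigma(S)=|S\sm V_0|-e_S/2-(1/2-\eps)o_S. \]
We call the pattern \emph{controllable} if $o_V>0$ and $\sigma(S)\ge\eps$ for all such $S$.

\begin{theo}[Bohman and Keevash]\label{BK}
Whp the process reaches step $m$ and the following hold.
\begin{enumerate}[(i)]
\item For all $i\le m$ and all $u$ we have $X_u=(1\pm\gamma)a_i\sqrt n$. Hence $|O(i)|=(1\pm\gamma)a_in^{3/2}/2$.
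\item For all $i\le m$ we have $Y_{uv}=(\psi_i\pm\gamma)a_i$ for all open $uv$, and all codegrees are at most $L^4$.
\item At step $m$ we have $Y_u=(1\pm\gamma)\psi_m\sqrt n$ for all $u$, and $X_{uv}=(1\pm\gamma)a^2$ for all open $uv$.
\item Every set of $s\le10^5$ vertices spans at most $2s$ pairs of $E(m)\cup O(m)$.
\item For every controllable pattern, every injection $V_0\to[n]$ whose image is independent in $G(m)$ has $(1+o(1))n^{|V\sm V_0|}(\psi_m/\sqrt n)^{e_V}(a/\sqrt n)^{o_V}$ injective extensions to $V$ that send the pairs not inside $V_0$ into $E(m)$ or $O(m)$, as marked.
\end{enumerate}
\end{theo}

Parts (i)--(iii) and (v) are contained in \cite[Theorem 2.13]{BK}, where the errors in (i)--(iii) are $\Ot(n^{-\eps/2})$; for $i<n^{1.01}$ use monotonicity of edges and open pairs. Our condition on $\sigma$ implies controllability up to step $m$ in the sense of that paper. Part (iv) follows from \cite[Lemma 3.11]{BK}, by which any fixed configuration of $2s+1$ edges and open pairs on $s$ vertices appears, while the process is being tracked, with probability at most $n^s(a/\sqrt n)^{2s+1}n^{o(1)}=o(1)$.

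We call $G(i)$ \emph{good} if it satisfies those assertions of Theorem \ref{BK} that concern step $i$.

\subsection{The main technical result}\label{sec:main}

Write $\Bin(\Omega,\theta)$ for the random subset of $\Omega$ that contains each element independently with probability $\theta$. For a random $U\sub\Omega$, write $U\preceq_\zeta\Bin(\Omega,\theta)$ if some coupling has $U\sub\Bin(\Omega,\theta)$ with probability at least $1-\zeta$. We use the following standard criterion.

\begin{lemma}\label{seq}
Let $\Omega$ be finite and ordered. For each $e\in\Omega$, let $\mc F_e$ be a $\sigma$-field that determines which elements before $e$ lie in $U$. Then $U\preceq_\zeta\Bin(\Omega,\theta)$ with $\zeta=\sum_e\EE\big(\PP(e\in U\mid\mc F_e)-\theta\big)_+$.
\end{lemma}

\begin{proof}
By Jensen's inequality we may assume that $\mc F_e$ is generated by the earlier indicators. Generate both sets in order, deciding $e$ in both with the same uniform variable. The term for $e$ in $\zeta$ is then the probability that $e$ joins $U$ but not the binomial set.
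\end{proof}

Now fix a good $G(m)$ and let $O=O(m)$. Every triangle in $E(m)\cup O$ has two or three open sides, and we call its set of open sides a \emph{block}. Two blocks share at most one pair. To generate the rest of the process, give the pairs in $O$ independent uniform \emph{birth times} in $[0,1]$. In order of birth, \emph{accept} a pair unless it lies in a block whose other members have all been accepted.

A \emph{walk} of length $j$ is a sequence $e_0,h_1,e_1,\dots,h_j,e_j$, where $e_{i-1},e_i$ are distinct members of the block $h_i$, and $h_i\ne h_{i+1}$. Thus it is a non-backtracking walk in the incidence graph of pairs and blocks. Walks define distances and balls in $O$. A \emph{cycle} is a walk that forms a cycle in the incidence graph. Let
\[ \ell=70, \]
and let $\mc C$ be the set of pairs lying on a cycle of length at most $4\ell$. We call $R\sub O$ \emph{sparse} if every ball of radius $4\ell$ contains at most $L^4$ members of $R$.

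\begin{theo}\label{final}
Condition on a good $G(m)$, let $R\sub O$ be sparse, and let $\zeta=n^{-10}$.
\begin{enumerate}[(i)]
\item We have $R\cap E(G)\preceq_\zeta\Bin(R,(1+\beta)\pi)$.
\item If no walk of length between $1$ and $4\ell$ leads from $R$ to $R\cup\mc C$, then also $R\sm E(G)\preceq_\zeta\Bin(R,1-(1-\beta)\pi)$.
\end{enumerate}
\end{theo}

\section{Coupling}\label{sec:couple}

In this section we prove Theorem \ref{couple}, assuming Theorem \ref{final}. Take $\eps\le\delta/1200$ and let $\Omega_i$ be the set of pairs of $O(i)$ inside $A$. For $f\in O(i)$, let $\Cl(f)$ be the set of other open pairs that become closed if $f$ is selected. Note that $e\in\Cl(f)$ if and only if $f\in\Cl(e)$. If $G(i)$ is good, then for distinct open pairs $e,e'$ we have
\begin{equation}\label{eq:Cl}
|\Cl(e)|=2(\psi_i\pm\gamma)a_i,\qquad |\Cl(e)\cap\Cl(e')|\le2L^4.
\end{equation}
For the second bound, note that a pair closing both $e$ and $e'$ must meet both. With at most four exceptions, this forces $e=xu$, $e'=xv$ and the pair to be $xw$ for a common neighbour $w$ of $u,v$.

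Call $G(i)$ \emph{$A$-good} if it is good, if $|\Cl(f)\cap\Omega_i|\le L^4n^{-\eps}a_i$ for all $f\in O(i)$, and if, in the case $i=m$, the set $\Omega_m$ is sparse.

\begin{lemma}\label{Agood}
Whp $G(i)$ is $A$-good for all $i\le m$.
\end{lemma}

\begin{proof}
By symmetry we may fix a good history and choose $A$ uniformly among sets of its size. Each member of $\Cl(f)$ is determined by its vertex outside $f$. So $|\Cl(f)\cap\Omega_i|$ is at most a hypergeometric variable with mean at most $2Ln^{-\eps}a_i$, and by Chernoff's inequality the required bound fails with probability at most $\exp(-L^4)$.

At step $m$ each pair shares a block with at most $D^2$ others. A ball of radius $4\ell$ therefore covers $O(D^{8\ell})\le n^{\delta/2}$ vertices. The probability that more than $L^2$ of them lie in $A$ is at most $n^{-\delta L^2/2}$. A union bound completes the proof.
\end{proof}

The densities in our backward induction are
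\[ \theta_i=(1+\beta)(\Psi-\psi_i)/a_i. \]
Thus $\theta_m=(1+\beta)\pi$ and $\theta_0=(1+\beta)\Psi/\sqrt n$. The next lemma is the inductive step.

\begin{lemma}\label{step}
Fix $i<m$ and an $A$-good $G(i)$. Select $f\in O(i)$ uniformly to form $G(i+1)$. Given $f$, let $Z'$ be distributed as $\Bin(\Omega_{i+1},\theta_{i+1})$, and let $Z^*=Z'\cup(\{f\}\cap\Omega_i)$. Then $Z^*\preceq_\zeta\Bin(\Omega_i,\theta_i)$ with $\zeta=n^{-10}$.
\end{lemma}

\begin{proof}
Write $\Omega=\Omega_i$, $\theta=\theta_{i+1}$, $Q=|O(i)|$ and $C_f=\Cl(f)\cap\Omega$. Then
\[ 1\le\theta a_i\le L,\qquad \theta|C_f|=\Ot(n^{-\eps}),\qquad |\Omega|\le2n^{-\eps}Q, \]
the last by Theorem \ref{BK}(i). As $\Omega_{i+1}=\Omega\sm(C_f\cup\{f\})$, the law of $Z^*$ has density $g=Q^{-1}\sum_{f\in O(i)}g_f$ with respect to that of $\Bin(\Omega,\theta)$, where
\[ g_f(Z)=\frac{\mathbf 1[C_f\cap Z=\emptyset]}{(1-\theta)^{|C_f|}}\cdot
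\begin{cases}1&\text{if }f\notin\Omega,\\ \mathbf 1[f\in Z]/\theta&\text{if }f\in\Omega.\end{cases} \]

Fix $e\in\Omega$. Call $Z\sub\Omega\sm\{e\}$ \emph{typical} if
\[ |Z|\le3\theta n^{-\eps}Q\qquad\text{and}\qquad\sum_{e'\in Z}|\Cl(e)\cap\Cl(e')|\le\gamma a_i. \]
For a binomial set of density $\theta$, the sum has independent terms bounded by $2L^4$, and its mean is at most $\theta\sum_{f\in\Cl(e)}|C_f|=\Ot(n^{-\eps}a_i)$. Since $\gamma a_i\ge n^{\eps/2}$ and $\theta n^{-\eps}Q\ge n$, Chernoff's inequality shows that both conditions hold with probability $1-n^{-\omega(1)}$. As $g\le2/\theta\le n$, the set $Z^*\sm\{e\}$ is also typical with probability $1-n^{-\omega(1)}$.

Let $Z$ be typical. All but $|\Omega|+2La_i|Z|=\Ot(n^{-\eps}Q)$ pairs $f$ satisfy $f\notin\Omega$ and $C_f\cap Z=\emptyset$, and these have $g_f(Z)=1+\Ot(n^{-\eps})$. The other terms $g_f(Z)$ total at most $2|Z|/\theta$. Hence $g(Z)=1+\Ot(n^{-\eps})$. Next,
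\[ Q\big(g(Z\cup\{e\})-g(Z)\big)=g_e(Z\cup\{e\})-\sum_{f\in\Cl(e)}g_f(Z). \]
The first term is at most $(1+\Ot(n^{-\eps}))/\theta$. In the sum we have $g_f(Z)\ge1$ unless $f\in C_e$ or $C_f$ meets $Z$, which excludes at most $2\gamma a_i$ pairs. By \eqref{eq:Cl},
\[ x:=\frac{g(Z\cup\{e\})}{g(Z)}-1\le\frac{1/\theta-2\psi_ia_i+\Ot(\gamma a_i)}{Q}. \]
The probability that $e\in Z^*$ given $Z^*\sm\{e\}=Z$ equals $\theta+\theta(1-\theta)x/(1+\theta x)$. This increases with $x$, so it is at most
\[ \theta+\frac{2}{a_in^{3/2}}\big(1-2\psi_ia_i\theta+\Ot(\gamma)\big). \]
On the other hand, Taylor expansion of $(\Psi-\psi)\exp(\psi^2)$ gives
\[ \theta_i=\theta+\frac{2}{a_in^{3/2}}\big(1+\beta-2\psi_ia_i\theta+\Ot(n^{-3/2})\big), \]
which is larger. Now apply Lemma \ref{seq} with $\mc F_e$ generated by $Z^*\sm\{e\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{couple}]
Let $U_i$ be the set of edges of $G[A]$ added after step $i$. Let $\zeta_i\le1$ be the least $\zeta$ for which $U_i\preceq_\zeta\Bin(\Omega_i,\theta_i)$ conditionally on $G(i)$; it is a function of $G(i)$. If $G(m)$ is $A$-good then $\zeta_m\le n^{-10}$, by Theorem \ref{final}(i).

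Suppose that $i<m$ and $G(i)$ is $A$-good. In the notation of Lemma \ref{step}, given $f$ we can arrange $U_{i+1}\sub Z'$, and so $U_i\sub Z^*$, except with probability $\zeta_{i+1}$. Composing with the coupling from that lemma gives $\zeta_i\le\EE[\zeta_{i+1}\mid G(i)]+n^{-10}$. We iterate this up to step $m$ or the first step that is not $A$-good. By Lemma \ref{Agood} we obtain $\zeta_0\le(m+1)n^{-10}+o(1)$. This proves the theorem with $c=\eps/5$.
\end{proof}

\section{Local structure}\label{sec:local}

Throughout this section and the next two we fix a good $G(m)$. Each pair lies in $(1\pm\gamma)D$ blocks of size two and $(1\pm\gamma)a^2$ blocks of size three. In particular, a ball of fixed radius $r$ has $O(D^{2r})$ members.

Give a step of a walk \emph{weight} $1/D$ if its block has size two, and $1/(2a^2)$ otherwise. Both weights lie in $[D^{-2},D^{-1}]$. The weight of a walk is the product of the weights of its steps. Let $K_j(e,f)$ be the total weight of walks of length $j$ from $e$ to $f$, and $K_j(e,F)=\sum_{f\in F}K_j(e,f)$. Then $K_j$ is symmetric and $K_j(e,O)\le3^j$.

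\begin{lemma}\label{local}\leavevmode
\begin{enumerate}[(i)]
\item For any $e,f\in O$ there are $O(1)$ walks of length at most $10^4$ from $e$ to $f$.
\item Every ball of radius $13\ell$ contains $O(1)$ members of $\mc C$.
\item Suppose $r\le10^4$ and every ball of radius $r$ contains at most $k$ members of $F$. Then $K_j(e,F)=O(3^jkD^{-r})$ for all $e$ and all $j\ge r$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i) we use a closure argument in the style of Shelah and Spencer \cite{SS}. For a vertex set $S$, let $d(S)$ be $2|S|$ minus the number of pairs of $E(m)\cup O$ inside $S$. Suppose that $S\supseteq e\cup f$, and that some walk from $e$ to $f$ uses a vertex outside $S$. We claim that adding all vertices of the walk to $S$ decreases $d$.

The triangle of $h_i$ consists of $e_{i-1}$ and one further vertex $w_i$, which belongs to $e_i$. Add the new vertices in order of first appearance. Each brings at least two pairs. If $w_i$ is the last one added, then $e_i\ne f$, so the walk has another step. The vertex $w_{i+1}$ is outside the triangle of $h_i$, is joined to $w_i$, and is already present when $w_i$ is added. So $w_i$ brings at least three pairs, proving the claim.

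Start from $S=e\cup f$, where $d(S)\le8$, and enlarge $S$ in this way while possible, using walks of length at most $10^4$. Nine enlargements would contradict Theorem \ref{BK}(iv). Hence all the walks in (i) lie inside one set of at most $10^5$ vertices, and (i) follows.

For (ii), consider a cycle of length at most $4\ell$ that meets the ball about $e$. Follow a shortest path in the incidence graph from $e$ to the cycle, go once around it, and return. This is a walk from $e$ to $e$ of length at most $30\ell$ that contains the cycle, so (i) applies.

Finally, (i) gives $K_r(e',F)=O(kD^{-r})$ for every $e'$. We obtain (iii) by splitting off the last $r$ steps of each walk.
\end{proof}

\section{Stability}\label{sec:stable}

In this section we solve the process on a tree. The numbers of blocks at different pairs agree only up to a relative error of about $a^{-1/2}$, and a naive estimate allows errors to grow by a factor of about $a$. We therefore begin with a form of self-correction.

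\subsection{Fans and ladders}

We use the maximum norm on vectors and the corresponding operator norm on matrices. For $k=2,3$, let $J_k(e,f)=1$ if $e\ne f$ lie in a common block of size $k$, and $J_k(e,f)=0$ otherwise. For $\kappa\in[0,1]$ let
\[ N_\kappa=(1-\kappa)J_2/D+\kappa J_3/(2a^2). \]

\begin{lemma}\label{semigroup}
Uniformly in $\kappa\in[0,1]$ and $\tau\ge0$, we have $\|\exp(-\tau N_\kappa)\|=O(\exp(\tau/20))$.
\end{lemma}

\begin{proof}
Define a matrix $B_2$ on \emph{ordered} open pairs as follows. Its entry from $(u,v)$ to $(u,w)$ is $(1-\kappa)/(\psi_ma)$ if $vw$ is an edge, and $\kappa/a^2$ if $vw$ is open. All other entries are zero. Define $B_1$ likewise, changing the first coordinate. Both are symmetric with row sums $1+o(1)$. With $B=B_1+B_2$, the matrix $N_\kappa$ is the restriction of $B/2$ to functions that ignore the order of a pair.

Let $\Pi$ be the matrix that averages over all ordered open pairs, so that $B_i\Pi$ and $\Pi B_i$ are both $\Pi+o(1)$. A \emph{run} in a word is a maximal string of equal letters. We claim that
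\begin{enumerate}[(a)]
\item $B_i^{M+1}=B_i^M+o(1)$ for $i=1,2$;
\item every fixed word in $B_1,B_2$ with at least $2M$ runs equals $\Pi+o(1)$.
\end{enumerate}

A word defines patterns as follows. Start with an ordered open pair, the first \emph{rung}. Each letter replaces the corresponding vertex of the current rung by a new vertex, giving the next rung, which is marked open. The new vertex is also joined to the one it replaces by a \emph{stringer}, which may have either mark. The base consists of the first and last rungs. We consider \emph{fans}, which come from $B_i^M$, and \emph{ladders}, which come from words with exactly $2M$ runs, each of length at most $M$.

These patterns are controllable. To see this, take $V_0\subsetneq S\sub V$. Whether the pattern is read forwards or backwards, each non-base vertex arrives with one rung and one stringer, and so contributes at least $1-(1/2-\eps)-1/2=\eps$ to $\sigma(S)$. Suppose that $S$ misses a vertex of a fan, or both vertices of a rung of a ladder. Reading forwards from the start and backwards from the end, as far as this gap, accounts for every pair counted in $\sigma(S)$. Hence $\sigma(S)\ge\eps$.

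Otherwise $|S\sm V_0|\ge M-1$; for a ladder this holds because the rungs reached after $0,2,\dots,2M$ runs are disjoint. Now read forwards throughout. At most four pairs arrive with the vertices of the last rung, so $\sigma(S)\ge(M-1)\eps-2\ge\eps$.

Apply Theorem \ref{BK}(v) and sum over the markings of the stringers. The entry of $B_2^M$ from $(u,v)$ to $(u,v')$ is at least $(1-o(1))/(a\sqrt n)$ whenever $v'\ne v$ and $vv'\notin E(m)$. This covers all but a $o(1)$ fraction of the open pairs $(u,v')$. As the row sums are $1+o(1)$, it follows that $B_2^M=\Pi_2+o(1)$, where $\Pi_2$ averages over open pairs with the same first coordinate. Since $B_2\Pi_2=\Pi_2+o(1)$, and the same argument applies to $B_1$, we have (a).

Similarly, in each row of a ladder word, all but a $o(1)$ fraction of the entries are at least $(1-o(1))/(an^{3/2})$. So the word equals $\Pi+o(1)$. For a general word as in (b), shorten the runs using (a), replace a ladder subword by $\Pi$, and absorb the other letters. This proves (b).

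Now let $\Phi(z)=(z-2)\big(z^M(z-1)\big)^{2M}$. By (a), $B^M(B-I)$ is, up to $o(1)$, a fixed linear combination of words that contain both letters. By (b), its $2M$th power is a constant multiple of $\Pi$, up to $o(1)$. As $(B-2I)\Pi=o(1)$, we obtain $\Phi(B)=o(1)$.

Write $\Phi(z)I-\Phi(B)=(zI-B)\Phi_1(z,B)$, where $\Phi_1$ is a polynomial. If $|z|\le4$ and $z$ has distance at least $1/10$ from $\{0,1,2\}$, then the left side has an inverse of norm $O(1)$, and hence so does $zI-B$. Since $\|B\|\le3$, the spectrum of $B$ lies inside the circles of radius $1/10$ about $0$, $1$ and $2$. Cauchy's formula on these circles gives $\|\exp(-\tau B/2)\|=O(\exp(\tau/20))$.
\end{proof}

\subsection{Survival in the tree}

For $e\in O$, let $T_e$ be the rooted tree whose \emph{nodes} are the walks from $e$, the children of a walk being its extensions by one step. The \emph{label} of a node is its last pair. The children of $x$ that use a given block form a \emph{group below $x$}, which has one or two members.

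Give the nodes independent uniform birth times $b(x)\in[0,1]$, and put $b(c)=\max_{x\in c}b(x)$ for a group $c$. A group is \emph{live} if all its members are live, and a node $x$ is \emph{live} if no group $c$ below $x$ with $b(c)<b(x)$ is live. This recursion almost surely terminates, as the expected number of paths of length $j$ from a node with decreasing birth times is at most $D^{2j}/j!$.

Let $\rho_e(s)$ be the probability that no live group $c$ below the root of $T_e$ has $b(c)<s$. Define $\rho_{e,h}(s)$ in the same way, ignoring the group given by the block $h\ni e$. Let $P_e(s)=\int_0^s\rho_e$ and $P_{e,h}(s)=\int_0^s\rho_{e,h}$. Disjoint subtrees are independent, so
\begin{equation}\label{eq:rec}
\rho_e(s)=\prod_{h\ni e}\Big(1-\prod_{f\in h\sm\{e\}}P_{f,h}(s)\Big),
\end{equation}
and $\rho_{e,h}$ is the same product without the factor for $h$.

To describe the solution, define $\varphi$ on $[0,1]$ by $\varphi(0)=\psi_m$ and $\varphi'=\sqrt n\exp(-\varphi^2)$. Put
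\[ \rho=\exp(\psi_m^2-\varphi^2),\qquad P(s)=\int_0^s\rho=(\varphi(s)-\psi_m)/a. \]
Then $-\log\rho=DP+a^2P^2$ and $(1/\rho)'=2\varphi a\ge D$. Also $\int_\Psi^{\varphi(1)}\exp(u^2)\,du=\int_0^{\psi_m}\exp(u^2)\,du\le\psi_m\sqrt n/a$, so $\varphi(1)=\Psi+\Ot(1/a)$. Therefore
\begin{equation}\label{eq:rho}
\rho(s)\le\frac1{1+Ds},\qquad 1/\rho(1)=\Ot(a),\qquad P(1)=(1+\Ot(1/a))\pi.
\end{equation}

\begin{lemma}\label{tree}
For all $e\in O$ and $s\in[0,1]$ we have $\rho_e(s)=(1\pm a^{-1/3})\rho(s)$, and every factor in \eqref{eq:rec} is $1-\Ot(1/a)$.
\end{lemma}

\begin{proof}
Suppose that all $\rho_e$ and $\rho_{e,h}$ are $(1\pm a^{-1/4})\rho$ on an interval $[0,s^*]$. We prove the assertions of the lemma on this interval. They strictly improve the supposition, so by continuity they then hold on all of $[0,1]$.

We have $P_{f,h}\le2P=\Ot(1/a)$, so the factors in \eqref{eq:rec} are as stated. Hence $P_{f,h}=(1+\Ot(1/a))P_f$. Let $z_e=a(P_e-P)$, so that $\|z\|=\Ot(a^{-1/4})$. Taking logarithms in \eqref{eq:rec} gives the following, with sums over blocks:
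\begin{align*}
-\log\rho_e&=\sum_{\{e,f\}}P_f+\sum_{\{e,f,f'\}}P_fP_{f'}+\Ot(1/a)\\
&=DP+a^2P^2+a^{-1}\big((J_2+PJ_3)z\big)_e+\Ot(\gamma).
\end{align*}
Here the terms quadratic in $z$ total $\Ot(a^{-1/2})$ and are absorbed in the error. With $\kappa=1-\psi_m/\varphi$ we have $a^{-1}(J_2+PJ_3)=2\varphi N_\kappa$. Exponentiating,
\begin{equation}\label{eq:ratio}
\rho_e/\rho=1-2\varphi(N_\kappa z)_e+\Ot(\gamma).
\end{equation}
Change variable to $\tau=-\log\rho$, for which $d\tau/ds=2\varphi a\rho$. As $dz_e/ds=a(\rho_e-\rho)$, we get
\[ dz/d\tau=-N_\kappa z+\Ot(\gamma),\qquad z(0)=0. \]

By Lemma \ref{semigroup} there is a constant $\tau_0>0$ with $\|\exp(-\tau_0N_\kappa)\|\le\exp(\tau_0/10)$ for all $\kappa$. Since $d\kappa/d\tau=\psi_m/(2\varphi^3)=o(1)$, the solution operator of $dz/d\tau=-N_\kappa z$ over an interval of length $\tau_0$ is within $o(1)$ of such an exponential. Its norm is thus at most $\exp(\tau_0/9)$, and over any interval of length $\tau$ the norm is $O(\exp(\tau/9))$.

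By \eqref{eq:rho} we always have $\exp(\tau)=\Ot(a)$. Variation of constants now gives $\|z\|=\Ot(\gamma a^{1/9})=O(a^{-0.37})$, and \eqref{eq:ratio} completes the proof.
\end{proof}

\section{The final phase}\label{sec:search}

In this section we transfer Lemma \ref{tree} to the process and prove Theorem \ref{final}.

\subsection{The search}

To \emph{test} a group $c$ whose birth times are known, first reveal the birth times of all children of its members, one at a time. List the groups $c'$ that lie below some $x\in c$ and have $b(c')<b(x)$, in increasing order of $b(c')$. Test them in turn, stopping as soon as one is live. Then $c$ is live exactly when none was found to be live. The \emph{search} of $T_e$ reveals the birth time of the root and tests it as a group of size one. Note that the two members of a group share a single list; this is what keeps the search small.

Let $w_j=4D^8(4\log2D)^k/k!$, where $k=\max\{j-2,0\}$. Then
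\begin{equation}\label{eq:w}
\sum_{j\ge0}3^jw_j=O\big(D^8(2D)^{12}\big)\le D^{21}.
\end{equation}

\begin{lemma}\label{path}
Let $x_0,\dots,x_j$ be a descending path in $T_e$, and let $\wt$ be the product of the weights of its steps. There is an event $\mc E(x_0,x_j)$, of probability at most $w_j\wt$, that holds whenever $x_j$ is revealed. For $j\le3$ it is the sure event. Otherwise it depends only on the birth times of strict descendants of $x_1$ that are not descendants of $x_j$. The same is true if some groups below the root are deleted.
\end{lemma}

\begin{proof}
For $j\le3$ we have $w_j\wt\ge1$, so let $j\ge4$. Let $c_i$ be the group containing $x_i$, and put $s_i=b(c_i)$ and $u_i=1+Ds_i\le2D$. Let $\mc E(x_0,x_j)$ be the event that the following hold for all $2\le i\le j-2$:
\begin{itemize}
\item $s_{i+1}<s_i$;
\item for each $x\in c_i$, no live group $c'\ne c_{i+1}$ below $x$ has $b(c')<\min\{b(x),s_{i+1}\}$.
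\end{itemize}
If $x_j$ is revealed then $c_2,\dots,c_{j-1}$ are all tested, so the event holds. It depends only on the stated birth times.

Condition on the birth times in $c_2,\dots,c_{j-1}$. The requirements for different nodes $x$ concern disjoint subtrees. By Lemma \ref{tree} and \eqref{eq:rho}, the one for $x\in c_i$ has probability at most $4/(1+D\min\{b(x),s_{i+1}\})$. If $|c_i|=1$, this group therefore contributes at most $(4/D)\,du_i/u_{i+1}$ to the integral over birth times. If $|c_i|=2$, we choose which member is born at $s_i$ and integrate over the birth time of the other. The contribution is at most
\[ 2\cdot\frac4{u_{i+1}}\cdot\frac4D\Big(\log u_{i+1}+\frac{u_i}{u_{i+1}}\Big)\frac{du_i}D
\le\frac{64\log2D}{D^2}\Big(\frac{u_i}{u_{i+1}}\Big)^2\frac{du_i}{u_i}. \]
Since $\eps$ is small, $64D^{-2}\log2D\le4/(2a^2)$. So in both cases the contribution is at most $4(u_i/u_{i+1})^2\,du_i/u_i$ times the weight of step $i$. The last group $c_{j-1}$ contributes at most $2\,ds_{j-1}\le4\,du_{j-1}/u_{j-1}$.

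The ratios telescope to at most $4D^2$. The weights of steps $1$, $j-1$ and $j$ have not appeared, and their product is at least $D^{-6}$. Finally, the integral of $\prod du_i/u_i$ over $2D\ge u_2>\dots>u_{j-1}\ge1$ is $(\log2D)^{j-2}/(j-2)!$. Multiplying these bounds gives $w_j\wt$.
\end{proof}

Thus the expected number of revealed nodes at depth $j$ with labels in $F$ is at most $w_jK_j(e,F)$. By \eqref{eq:w}, the search reveals at most $D^{21}$ nodes on average. If $r\le10^4$ and every ball of radius $r$ contains at most $k$ members of $F$, then Lemma \ref{local}(iii) gives
\begin{equation}\label{eq:hit}
\sum_{j\ge r}w_jK_j(e,F)=O(kD^{21-r}).
\end{equation}

\subsection{Pruning}

Fix a sparse set $R$. For $e\in R$, \emph{prune} a block $h\ni e$ if some walk of length at most $4\ell$ begins with $e,h$ and ends in $R\cup\mc C$. Let $T_e^*$ be obtained from $T_e$ by deleting the corresponding groups below the root, with their descendants. By Lemma \ref{local}(i),(ii), only $O(L^4)$ blocks are pruned at $e$. So Lemma \ref{tree} and \eqref{eq:rho} give
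\begin{equation}\label{eq:live}
\PP(\text{the root of }T_e^*\text{ is live})=(1\pm2a^{-1/3})\pi.
\end{equation}
Let the \emph{zone} $\Lambda_e$ be the set of labels at depth at most $\ell$ in $T_e^*$.

\begin{lemma}\label{zones}
If $e,e'\in R$ are distinct, then no node of $T_e^*$ at depth at most $3\ell$ has its label in $\Lambda_{e'}$. In particular, the zones are disjoint.
\end{lemma}

\begin{proof}
Otherwise there are walks in $T_e^*$ and $T_{e'}^*$, of lengths at most $3\ell$ and $\ell$, that end at the same pair. Cancel their longest common final segment in the incidence graph. If the whole first walk is cancelled, then the second passes through $e$, so its first block was pruned. If not, the remainder of the first walk followed by the reversed remainder of the second is a walk from $e$ to $e'$, so the first block of the first walk was pruned. Both cases are contradictions.
\end{proof}

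Search the trees $T_e^*$, $e\in R$, independently. Let $\iota_e(F)$ be the expected number of nodes with labels in $F$ that the complete search of $T_e^*$ reveals. We \emph{abandon} this search just before it would reveal
\begin{enumerate}[(A)]
\item a non-root node with label in $F_e:=\mc C\cup\bigcup_{e'\ne e}\Lambda_{e'}$, or
\item a node whose label it has already met, or
\item more than $D^{24}$ nodes.
\end{enumerate}
Let $W_e$ be the set of labels revealed before the search ends or is abandoned. The sets $W_e$ are independent, have size at most $D^{24}$, and satisfy $W_e\cap\Lambda_{e'}=\emptyset$ for $e'\ne e$.

\begin{lemma}\label{abandon}
For each $e\in R$ the following hold.
\begin{enumerate}[(i)]
\item The search of $T_e^*$ is abandoned with probability $O(D^{-3})$.
\item With probability $1-n^{-\omega(1)}$ we have $\sum_{e'\ne e}\iota_e(W_{e'})\le D^{-2}$.
\end{enumerate}
\end{lemma}

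\begin{proof}
By pruning and Lemma \ref{zones}, a node as in (A) has depth greater than $3\ell$. A ball of radius $3\ell$ meets at most $L^4$ zones, so it contains $O(L^4D^{2\ell})$ members of $F_e$. By \eqref{eq:hit}, the expected number of such nodes in the complete search is
\begin{equation}\label{eq:A}
O(L^4D^{21-\ell})\le D^{-4}.
\end{equation}
By Markov's inequality, (C) has probability at most $D^{-3}$.

For (B), suppose the complete search reveals distinct nodes $x,x'$ with the same label, and let $y$ be their last common ancestor. If both are within $\ell$ steps of $y$, then the route between them gives a closed walk of positive length at most $2\ell$, which contains a cycle. Some revealed non-root node then has its label in $\mc C$, and this is covered by \eqref{eq:A}.

So assume that $x'$ is more than $\ell$ steps below $y$. The events $\mc E(\mathrm{root},y)$, $\mc E(y,x)$ and $\mc E(y,x')$ all hold, and by Lemma \ref{path} they are independent. We sum first over $x'$, using \eqref{eq:hit} with $F$ the single label of $x$, and then over $x$ and $y$, using \eqref{eq:w}. The total is $O(D^{63-\ell})$. This proves (i).

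For (ii), a label $f\notin\Lambda_e$ occurs in $T_e^*$ only at depths greater than $\ell$, so $\iota_e(f)=O(D^{21-\ell})$ by \eqref{eq:hit}. Hence the independent terms $\iota_e(W_{e'})$ are each $O(D^{45-\ell})\le D^{-4}$. Their sum has mean
\[ \sum_{f\notin\Lambda_e}\iota_e(f)\sum_{e'\ne e}\PP(f\in W_{e'}). \]
If $f$ lies in some zone, the inner sum is at most $1$, so by \eqref{eq:A} these $f$ contribute at most $D^{-4}$. If $f$ lies in no zone, then by symmetry of $K_j$ the inner sum is at most $\sum_{j\ge\ell}w_jK_j(f,R)=O(L^4D^{21-\ell})$. These $f$ contribute $O(L^4D^{42-\ell})$. So the mean is at most $2D^{-4}$, and by Chernoff's inequality the sum exceeds $D^{-2}$ with probability at most $\exp(-D^2)$.
\end{proof}

\subsection{Proof of Theorem \ref{final}}

We first relate the trees to the process. Suppose that every node of $T_e$ is given the actual birth time of its label. Let $x$ be the root, or a node born before its parent. We claim that $x$ is live exactly when its label $f$ is accepted. Indeed, $f$ is rejected exactly when some block containing $f$ has all its other members born earlier and accepted. The block through which $x$ was reached cannot be such a block, as it contains the label of the parent. The other blocks correspond to the groups below $x$, so the claim follows by induction on birth time.

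Now order $R$, and construct the actual birth times from the independent searches. Run these in order, and whenever a node is revealed, copy its birth time to its label. Stop copying from the search of $T_e^*$ if it is abandoned, or if it is about to reveal a label in $\bigcup_{e'<e}W_{e'}$. If neither happens, call $e$ \emph{settled}. At the end, give fresh uniform times to all remaining pairs. No pair receives two times, and each decision to copy is made before the time in question is seen. So the actual birth times are independent and uniform, as required.

If $e$ is settled, its search saw only actual birth times. By the claim, if $e$ is also accepted then the root of $T_e^*$ is live, since deleting groups below a live root leaves it live. Thus $R\cap E(G)$ is contained in the set $U$ of $e\in R$ that are unsettled or have a live root.

Let $\mc F_e$ be generated by the trees $T_{e'}^*$ with $e'<e$. By Lemma \ref{abandon}, with probability $1-n^{-\omega(1)}$ we have
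\[ \PP(e\text{ is unsettled}\mid\mc F_e)\le O(D^{-3})+\sum_{e'<e}\iota_e(W_{e'})\le2D^{-2}=o(\beta\pi). \]
The tree $T_e^*$ is independent of $\mc F_e$, so \eqref{eq:live} then gives $\PP(e\in U\mid\mc F_e)\le(1+\beta)\pi$. Part (i) follows from Lemma \ref{seq}.

Under the hypothesis of (ii) nothing is pruned, so a settled pair with a live root is accepted. We apply the same argument to the set of $e\in R$ that are unsettled or whose root is not live. \qed

\section{Degrees, colourings and independent sets}\label{sec:apps}

\subsection{Proof of Theorem \ref{edges}}

Let $\eps$ be a small absolute constant and condition on a good $G(m)$. Fix a vertex $v$ and let $O_v$ be the set of open pairs at $v$, so $|O_v|=(1\pm\gamma)a\sqrt n$. Let $F$ be the set of pairs within distance $4\ell$ of $\mc C$.

We first show that $F\cap O_v$ is negligible. By Lemma \ref{local}(ii), a ball of radius $9\ell$ contains $O(D^{8\ell})$ members of $F$. So $K_{9\ell}(e,F)=O(D^{-\ell})$ for all $e$, by Lemma \ref{local}(iii). On the other hand, a walk in $O_v$ can always be continued inside $O_v$ through $(1/2+o(1))D$ blocks of size two. Hence $K_{9\ell}(f,O_v)\ge3^{-9\ell}$ for $f\in O_v$. By symmetry,
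\[ 3^{-9\ell}|F\cap O_v|\le\sum_{e\in O_v}K_{9\ell}(e,F)=O(D^{-\ell}|O_v|). \]

Greedily partition $O_v\sm F$ into $O(D^{16\ell})\le n^{0.01}$ classes, so that distinct pairs in a class are at distance greater than $8\ell$. Each class $R$ is sparse. It also satisfies the hypothesis of Theorem \ref{final}(ii), as a closed walk of positive length contains a cycle. Since $|R|\le n^{0.51}$, that theorem and Hoeffding's inequality give
\[ |R\cap E(G)|=(1\pm\beta)\pi|R|\pm n^{1/3} \]
with probability $1-O(n^{-10})$. Summing over classes, with probability $1-O(n^{-9})$ the number of edges added at $v$ after step $m$ is $(1\pm2\beta)(\Psi-\psi_m)\sqrt n$. Adding the degree in $G(m)$ gives $(1\pm2\beta)\Psi\sqrt n$. A union bound over $v$ proves the theorem with $c=\eps/10$. \qed

\subsection{Proof of Theorem \ref{indep}}

We use two known results. {\L}uczak \cite{Lu} proved that if $p\to0$ and $|A|p\to\infty$ then whp
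\[ \chi(G_{A,p})=(1+o(1))\frac{|A|p}{2\log(|A|p)}. \]
Ajtai, Koml\'os and Szemer\'edi \cite{AKS} proved that a triangle-free graph on $N$ vertices has an independent set of size $\Omega(\sqrt{N\log N})$. By repeatedly removing such sets, its chromatic number is $O(\sqrt{N/\log N})$.

Fix $0<\delta<1/4$ and partition $[n]$ into sets with sizes between $n^{1-\delta}/2$ and $n^{1-\delta}$. For each part $A$, and $p$ as in Theorem \ref{couple}, we have $\log(|A|p)=(1/2-\delta+o(1))\log n$. So Theorem \ref{couple} and {\L}uczak's theorem show that
\[ \chi(G[A])\le\frac{(1+\delta)|A|p}{(1-2\delta)\log n} \]
with probability $1-o(1)$, uniformly over the parts. By Markov's inequality, whp the parts where this fails cover $o(n)$ vertices. As $G$ is triangle-free, their union can be coloured with $o(\sqrt{n/\log n})$ colours. We use a separate palette for each other part. Since $np=(1+o(1))\sqrt{\frac12n\log n}$, whp
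\[ \chi(G)\le\Big(\frac{1+\delta}{1-2\delta}+o(1)\Big)\sqrt{\frac n{2\log n}}. \]
As $\delta$ is arbitrary, this is the required upper bound on $\chi(G)$. The upper bound on $\alpha(G)$ is in \eqref{eq:old}. Both lower bounds now follow from $\alpha(G)\chi(G)\ge n$. \qed

\section{Concluding remarks}\label{sec:conclude}

We have not tried to optimise the exponent in Theorem \ref{edges}. Comparison with the binomial random graph suggests that the true relative error in the degrees is $n^{-1/4+o(1)}$. The order of the fluctuations of $e(G)$ is also left open.

It is natural to ask how large $A$ can be in Theorem \ref{couple}, if the factor $1+n^{-c}$ is relaxed to $1+o(1)$. Most edges of $G_{A,p}$ lie in no triangle when $|A|=o(n/\log n)$, and we expect this to be the correct range.

Finally, the proof of Lemma \ref{step} uses little about triangles beyond \eqref{eq:Cl} and the fact that a selected pair closes comparatively few pairs inside $A$. It may therefore be useful for other $H$-free processes.

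\end{document}
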